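# A universal power saving over the Moore–Shannon bound for connectivity in random networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** How sharply a connection probability can depend on the reliability of the edges is a basic question in both switching theory and percolation. Moore and Shannon proved in 1956 that, in a network with $m$ independent contacts, the slope is at most of order $m^{1/2}$. Amplifying a bias $\eta$ therefore requires at least of order $\eta^{-2}$ contacts. Better exponents have been obtained only under structural assumptions, such as a series–parallel decomposition or planar lattice geometry. We prove that the slope is at most of order $m^{1/2-c}$ in every finite undirected graph, where $c>0$ is an absolute constant. Hence no family of networks attains the exponent 2, even asymptotically. The proof repeatedly replaces the graph by a random minor that retains the edges relevant to a short interval of edge probabilities. We deduce that two-terminal connectivity is noise sensitive exactly when its largest influence tends to zero. We also deduce that the mean number of clusters per vertex in bond percolation on $\mathbb Z^d$ is twice continuously differentiable on $(0,1)$, including at the critical point, in every dimension.

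*Keywords:* Bernoulli percolation, network reliability, probability amplification, noise sensitivity, number of clusters

## 1 Introduction

A graph whose edges are open independently with probability $p$ describes both a circuit of unreliable relays (Moore & Shannon 1956) and a random medium (Grimmett 1999). In a circuit, a sharp dependence on $p$ turns a slight bias into a reliable signal. In a random medium, it determines the width of the critical window (Chayes et al. 1986).

Consider a graph with $m$ edges, and let $R(p)$ be the probability that two given vertices are connected. Moore & Shannon (1956) proved that

$$
R'(p)\le \left\{\frac{m\,R(p)(1-R(p))}{p(1-p)}\right\}^{1/2}. \tag{1}
$$

A network with $R(1/2-\eta)\le 1/4$ and $R(1/2+\eta)\ge 3/4$ thus has $\Omega(\eta^{-2})$ edges. The construction of Valiant (1984) achieves an exponent of about 3.27, which Boppana (1989) showed to be optimal among series–parallel networks. Dubiner & Zwick (1992) reached 2.99 with general networks and related the problem to percolation. As far as we know, it has remained open whether $\eta^{-2+o(1)}$ edges can suffice.

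Three difficulties stand in the way of an answer. First, (1) holds for every Boolean function, and its order is attained by majority. An improvement must use a property specific to connectivity. The inductive arguments available for formulas do not apply, because a general graph has no recursive decomposition.

Second, the relevant estimates from percolation need geometric input to pass the square root. The fluctuation method of Aizenman, Kesten & Newman (1987), simplified by Gandolfi, Grimmett & Russo (1988) and developed into the two-ghost inequality by Hutchcroft (2020), gives the exponent $1/2$. Improvements use planarity (Kesten 1987, van den Berg & Nolin 2020), the structure of $\mathbb Z^d$ (Cerf 2015), or a power-law bound on cluster sizes (Hutchcroft 2021). An arbitrary network has none of these properties.

Third, a bound of the form $o(m^{1/2})$ would not decide the question. A power saving requires a fixed gain that can be repeated over many scales.

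We resolve these difficulties by rescaling within the class of all finite networks. This yields 1) a power saving in (1), and with it a negative answer to the question above, 2) a criterion for noise sensitivity of connectivity in arbitrary graphs, and 3) twice continuous differentiability of the percolation free energy in every dimension.

Section 2 defines the model and the reduced networks. Section 3 states the estimates that lead to the main inequality, Section 4 gives three applications, and Section 5 discusses what remains open. Complete proofs follow in the Supplementary Material.

## 2 Model

A *network* $\mathcal N=(G,T)$ consists of a finite undirected multigraph $G=(V,E)$ and a set $T\subseteq V$ of *terminals*. Loops do not affect connectivity and are deleted. We write $m=|E|$ and $t=|T|$. The degree of $v$ is $d(v)$, and $d(A)=\sum_{v\in A}d(v)$ for $A\subseteq V$.

### 2.1 Model formulation

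Give the edges independent labels $U_e$, uniform on $(0,1)$. At level $p$, the edge $e$ is open if $U_e\le p$, and $\omega_e$ denotes the indicator of this event. The *clusters* are the vertex sets of the open components, and $C_v$ is the cluster of $v$. Define

$$
\nu(p)=\nu_{\mathcal N}(p)=\mathbb E\,\#\{\text{clusters at level }p\text{ that meet }T\}.
$$

From now on, we call an edge a *contact* if it joins two distinct clusters that both meet $T$. Let $X(p)$ be the number of contacts. The *influence* $I_e(p)$ is the probability that $e$ is a contact after it has been forced to be closed. Opening a closed edge lowers the number of terminal clusters by one if the edge is a contact, and otherwise leaves that number unchanged. Russo's formula therefore gives

$$
-\nu'(p)=\sum_{e\in E}I_e(p)=\frac{\mathbb E X(p)}{1-p}. \tag{2}
$$

**Example 1.** (Two-terminal reliability) If $t=2$, then $\nu=2-R$, and $I_e$ is the probability that $e$ is pivotal for the connection.

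**Example 2.** (Number of clusters) If $T=V$, then $\nu$ is the expected total number of clusters.

**Example 3.** (Ghost field) Colour each vertex $v$ *green* with probability $1-e^{-\gamma d(v)}$, independently of the other vertices and of the labels. This is a degree-weighted form of the field used by Aizenman & Barsky (1987). If $T$ is the green set, then the average of $\nu$ over $T$ is

$$
K_\gamma(p)=\mathbb E\sum_C\left(1-e^{-\gamma d(C)}\right),
$$

where the sum runs over all clusters.

### 2.2 Window-reduced networks

When $p$ varies in a short interval, most edges are either unchanged or irrelevant. We remove them as follows. A related use of networks of pivotal points appears in the planar theory of Garban, Pete & Schramm (2018).

**Definition 1.** Let $W=(a,a+w]\subseteq[0,1]$. Form the multigraph whose vertices are the clusters at level $a$ and whose edges are those with labels in $W$. Its terminals are the clusters meeting $T$. The *reduced network* $\mathcal N_W$ is obtained by keeping only the edges that lie on a simple path between two distinct terminals of this multigraph. Its number of edges is $m_W$.

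The reduced network is random and has at most $t$ terminals. It reproduces $\nu$ exactly on $W$.

**Proposition 1.** *For $0\le u\le1$, we have $\nu_{\mathcal N}(a+wu)=\mathbb E\,\nu_{\mathcal N_W}(u)$. In particular,*

$$
w\,|\nu_{\mathcal N}'(a+w/2)|=\mathbb E\,|\nu_{\mathcal N_W}'(1/2)|. \tag{3}
$$

By (3), a square-root bound reproduces itself if $\mathbb E m_W$ is about $w^2m$. We show that some window always does better.

## 3 Model Analysis

### 3.1 Cluster fluctuations

For a cluster $C$ at level $p$, let $E(C)$ be the set of edges with at least one endpoint in $C$, and put

$$
h(C)=\sum_{e\in E(C)}(p-\omega_e).
$$

The next statement is a finite-graph form of the argument of Aizenman, Kesten & Newman (1987).

**Proposition 2.** *For every $p\in(0,1)$ and $\lambda>0$,*

$$
p\,\mathbb E X(p)=\mathbb E\sum_{C\cap T\ne\emptyset}h(C),
\qquad
\mathbb E\sum_{C\cap T\ne\emptyset}h(C)^+\le 2\lambda m+\frac{t}{8\lambda}. \tag{4}
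$$

*Consequently, $p(1-p)|\nu'(p)|\le\sqrt{mt}$.*

### 3.2 Marked contacts

For $0<w\le1/2$, set

$$
p=\frac{1-w}{2},\qquad W=(p,p+w],\qquad \gamma=25w^2. \tag{5}
$$

Colour vertices green as in Example 3. A vertex is *marked* if it is green or a terminal, and a cluster is marked if it contains a marked vertex. Let $X^*$ be the number of edges joining two distinct marked clusters at level $p$.

A retained edge may reach the terminals through many other window edges. With the choice (5), the expected number of routes to the first marked cluster decays geometrically in their length. This gives a bound at a single level.

**Proposition 3.** *With the choices in (5), $\mathbb E m_W\le 8w\,\mathbb E X^*$.*

### 3.3 Window selection

In the fluctuation formula for $\mathbb EX^*$, the main contribution comes from clusters that touch about $w^{-2}$ edges. The cluster of a given vertex cannot be likely to have each of many well-separated sizes. At least one window in a fixed finite list is therefore economical.

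**Proposition 4.** *There is an absolute constant $w_0>0$ with the following property. For every network, there is a deterministic $w\in[w_0,1/2]$ such that the window in (5) satisfies*

$$
\mathbb E m_W\le \tfrac12\,w^2m+2^{13}t. \tag{6}
$$

### 3.4 The main inequality

Since $\mathcal N_W$ is again a network, the factor $1/2$ in (6) can be gained repeatedly.

**Theorem 1.** *There is an absolute constant $c\in(0,1/2)$ such that, for every network, every $F\subseteq E$ and every $p\in(0,1)$,*

$$
\rho\sum_{e\in F}I_e(p)\le 5\,t^{1/2+c}\,(\rho|F|)^{1/2-c},
\qquad \rho=\min(p,1-p).
$$

*In particular, $\rho\,|\nu'(p)|\le5\,t^{1/2+c}(\rho m)^{1/2-c}$.*

No assumption is made on degrees, symmetry or cluster sizes.

## 4 Case Study

### 4.1 Application to Relay Networks

The case $t=2$ answers the question in Section 1.

**Proposition 5.** *Let $0<\eta\le1/4$. A two-terminal network with $R(1/2-\eta)\le1/4$ and $R(1/2+\eta)\ge3/4$ has*

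$$
m\ge(160\eta)^{-2/(1-2c)}.
$$

*The optimal amplification exponent is therefore strictly larger than 2.*

Theorem 1 also applies to a box of side $L$ in $\mathbb Z^d$, with two opposite faces collapsed to terminals. For $p$ bounded away from 0 and 1, the crossing probability has slope $O(L^{d/2-cd})$. For these events, this is a strict form of the finite-size scaling inequality of Chayes et al. (1986).

### 4.2 Application to Noise Sensitivity

Let $\omega^\delta$ be obtained from $\omega$ by resampling each edge independently with probability $\delta$. A sequence of indicators $f_n$ is *noise sensitive* if $\operatorname{Cov}(f_n(\omega),f_n(\omega^\delta))\to0$ for every $\delta\in(0,1)$.

We use the following published criterion: if the parameters $p_n$ are bounded away from 0 and 1 and the sum of the squared influences of $f_n$ tends to zero, then $f_n$ is noise sensitive. It is due to Benjamini, Kalai & Schramm (1999) for $p_n=1/2$, and follows in general from Keller & Kindler (2013).

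**Proposition 6.** *Fix $\rho_0\in(0,1/2)$. For every two-terminal network and every $p\in[\rho_0,1-\rho_0]$,*

$$
\sum_e I_e(p)^2\le C(\rho_0)\Big(\max_e I_e(p)\Big)^{2c}.
$$

*A sequence of two-terminal connection events with parameters in this interval is noise sensitive if and only if its largest influence tends to zero. In particular, end-to-end crossings of $\{0,\dots,L\}\times(\mathbb Z/L\mathbb Z)^{d-1}$ are noise sensitive as $L\to\infty$, for every $d\ge2$.*

### 4.3 Application to the Percolation Free Energy

The free energy of bond percolation on $\mathbb Z^d$ is the mean number of clusters per vertex, $\kappa(p)=\mathbb E_p|C_0|^{-1}$. It is expected to have two derivatives at the critical point, but not three (Grimmett 1999). Continuous differentiability was proved by Aizenman, Kesten & Newman (1987). The second derivative was obtained in the plane by Kesten (1981) and in high dimensions by Yang & Zhang (1992).

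**Proposition 7.** *Fix $\rho_0\in(0,1/2)$, and let $K(p)$ be the expected number of clusters in a finite graph with $m$ edges. For $p,p'\in[\rho_0,1-\rho_0]$,*

$$
|K''(p)|\le C(\rho_0)\,m,\qquad |K''(p)-K''(p')|\le C(\rho_0)\,m\,|p-p'|^{c/(1+c)}.
$$

*For every $d$, the function $\kappa$ is twice differentiable on $(0,1)$, and $\kappa''$ is locally Hölder continuous with exponent $c/(1+c)$.*

## 5 Conclusion

We have shown that connectivity in a graph with independent edges is polynomially less steep than majority. The argument combines an exact rescaling identity with a bound on the number of edges that survive the rescaling.

The result has clear limits. The constant $c$ is effective but extremely small: the proof gives $c\ge e^{-168000}$, and we have not optimized it. We exclude the amplification exponent 2 but do not determine the optimal exponent. We also do not address the expected failure of the third derivative of $\kappa$. Finally, the proof uses the partition of an undirected graph into clusters, so directed networks would need a different argument.

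# Supplementary Material

## S1 Proof of Proposition 1

Condition on whether each label lies below, inside or above $W$. This determines $\mathcal N_W$. The rescaled labels $(U_e-a)/w$ of its edges are conditionally independent and uniform on $(0,1)$.

At level $a+wu$, two vertices of $T$ are connected exactly when their level-$a$ clusters coincide or are joined by a simple path of open window edges. Every edge of such a path belongs to $\mathcal N_W$. The two networks therefore have the same number of terminal clusters at the corresponding levels, which proves the first identity.

There are finitely many possible reduced networks, and their law does not depend on $u$. We may thus differentiate at $u=1/2$. All the derivatives are nonpositive, so (3) follows. ∎

## S2 Proof of Proposition 2

First, let $A_e$ be the event that an endpoint of $e$ is connected to $T$. This event does not depend on $\omega_e$, since an open path from $T$ can be stopped at the first endpoint of $e$ that it reaches. An edge belongs to $E(C)$ for two terminal clusters exactly when it is a contact, and it is then closed. Hence

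$$
\sum_{C\cap T\neq\emptyset}h(C)=\sum_e(p-\omega_e)\mathbf 1_{A_e}+pX(p).
$$

The sum on the right has mean zero, which gives the identity in (4).

Second, we define an exploration that is also used below. Fix an ordering of $E$ and a vertex $v$. Starting from the reached set $\{v\}$, repeatedly examine the first unexamined edge touching the reached set. If it is open, add its endpoints to that set. The exploration ends after $\tau_v=|E(C_v)|$ steps.

Extend the observed states by independent Bernoulli($p$) variables. This gives an i.i.d. sequence $\xi_1,\xi_2,\dots$. The cluster $C_v$ and the stopping time $\tau_v$ are functions of this sequence, and these functions do not depend on $p$. With $S_n=\sum_{i\le n}(p-\xi_i)$, we have

$$
h(C_v)=S_{\tau_v},\qquad \tau_v\le d(C_v). \tag{7}
$$

By Hoeffding's lemma, $\exp\{8\lambda(S_n-\lambda n)\}$ is a supermartingale. Therefore $M_v=\sup_{n\ge0}(S_n-\lambda n)$ satisfies $\mathbb P(M_v\ge z)\le e^{-8\lambda z}$, and $\mathbb E M_v\le1/(8\lambda)$.

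Now $M_v\ge0$ and $h(C_v)^+\le\lambda|E(C_v)|+M_v$. Choose one terminal in each terminal cluster and use $\sum_C|E(C)|\le2m$ to obtain

$$
\sum_{C\cap T\neq\emptyset}h(C)^+\le2\lambda m+\sum_{v\in T}M_v.
$$

Taking expectations proves the inequality in (4). The infimum of its right side over $\lambda$ is $\sqrt{mt}$, and (2) gives the last claim. ∎

## S3 Proof of Proposition 3

All clusters in this proof are taken at level $p\in[1/4,1/2]$. In a subgraph of $G$, vertices keep the marking probabilities that they have in $G$.

**Step 1: a derivative bound.** Let $H$ be an induced subgraph of $G$, and let $x$ be one of its vertices. Let $A$ be the event that the cluster of $x$ in $H$ is marked, and put $\theta=\mathbb P(A)$. Differentiating in $p$ with $\gamma$ held fixed, we claim that

$$
\theta'\le\frac{\theta}{\sqrt{\gamma p(1-p)}}. \tag{8}
$$

We use the decision-tree argument of O'Donnell & Servedio (2007). Explore from $x$ in $H$ as in S2. Inspect the mark of each vertex when it is first reached, beginning with $x$, and stop as soon as a marked vertex is found.

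Let $Q$ be the number of edges examined. Each of them touches a vertex that was inspected and found unmarked. Whether a vertex is inspected is independent of its own mark. Moreover,

$$
\gamma\,d(v)\,\mathbb P(v\text{ is unmarked})\le\mathbb P(v\text{ is marked}).
$$

This is trivial for a terminal, and otherwise follows from $ze^{-z}\le1-e^{-z}$. Since at most one marked vertex is inspected,

$$
\gamma\,\mathbb E Q\le\sum_v\mathbb P(v\text{ is inspected and marked})=\theta.
$$

Let $S$ be the sum of $\omega_e-p$ over the examined edges. Differentiating the probability of each exploration history gives $p(1-p)\theta'=\mathbb E[\mathbf 1_AS]$. Orthogonality of martingale increments gives $\mathbb ES^2=p(1-p)\mathbb EQ$. The Cauchy–Schwarz inequality now yields (8).

**Step 2: chains of clusters.** A *chain of length $\ell\ge0$ from $x$* consists of distinct clusters $B_0,\dots,B_\ell$ and edges $f_1,\dots,f_\ell$ such that:

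- $x\in B_0$;
- $f_i$ joins $B_{i-1}$ to $B_i$;
- $B_\ell$ is marked, and the earlier clusters are unmarked.

Let $Z_\ell(H,x)$ be the expected number of such chains in $H$. Then $Z_0(H,x)=\theta$. Chains of length one correspond to the closed pivotal edges of $A$. Russo's formula and (8) give

$$
Z_1(H,x)=(1-p)\theta'\le b\,Z_0(H,x),\qquad b=\frac{1-p}{\sqrt{\gamma p(1-p)}}. \tag{9}
$$

The event that a given set $B$ is the cluster of $x$ and is unmarked depends only on the edges touching $B$ and the marks in $B$. On this event, the other clusters are those of $H-B$. For $\ell\ge1$, it follows that

$$
Z_\ell(H,x)=\sum_{B\ni x}\mathbb P(C_x=B,\ B\text{ unmarked})
\sum_{\substack{f=uv\in E(H)\\ u\in B,\ v\notin B}}Z_{\ell-1}(H-B,v).
$$

Suppose that $Z_{\ell-1}\le b^{\ell-1}Z_0$ for all induced subgraphs and starting vertices. Comparing this formula with its case $\ell=1$ gives $Z_\ell(H,x)\le b^{\ell-1}Z_1(H,x)$. By (9) and induction,

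$$
Z_\ell(H,x)\le b^\ell Z_0(H,x)\qquad\text{for all }H,\ x\text{ and }\ell. \tag{10}
$$

**Step 3: pairs of chains.** Fix an edge $e=xy$ of $G$. Let $Y_{\ell,\ell'}$ be the expected number of pairs consisting of a chain of length $\ell$ from $x$ and a chain of length $\ell'$ from $y$, with no cluster in common.

Specify the vertex sets and edges of the chain from $y$. Let $B$ be the union of these sets, and suppose that $x\notin B$. The occurrence of this chain depends only on the edges touching $B$ and the marks in $B$. Conditionally on it, the expected number of admissible chains from $x$ is $Z_\ell(G-B,x)$.

Applying (10) and summing over the chain from $y$ gives $Y_{\ell,\ell'}\le b^\ell Y_{0,\ell'}$. The same argument with $x$ and $y$ exchanged gives

$$
Y_{\ell,\ell'}\le b^{\ell+\ell'}Y_{0,0}.
$$

Here $Y_{0,0}$ is the probability that $e$ is counted by $X^*$.

**Step 4: retained edges.** Suppose that $e$ belongs to $\mathcal N_W$. Then it lies on a simple path of window edges between two terminal clusters. Follow this path from each endpoint of $e$, away from $e$, until the first marked cluster. We obtain a pair of chains as in Step 3.

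Together with $e$, the pair has $\ell+\ell'+1$ distinct edges. All are closed at level $p$ and have labels in $W$. Given the marks and the configuration at level $p$, closed edges have labels in $W$ independently, each with probability $r=w/(1-p)$. By (5),

$$
r\le2w,\qquad rb=\frac{1}{5\sqrt{p(1-p)}}\le\frac{4}{5\sqrt3}<\frac12.
$$

A union bound gives

$$
\mathbb P(e\in\mathcal N_W)\le\sum_{\ell,\ell'\ge0}r^{\ell+\ell'+1}Y_{\ell,\ell'}
\le\frac{r\,Y_{0,0}}{(1-rb)^2}\le8w\,Y_{0,0}.
$$

Summing over $e$ completes the proof. ∎

## S4 Proof of Proposition 4

Fix the absolute constants

$$
\varepsilon=2^{-22},\qquad J=\left\lceil\varepsilon^{-4}e^{1/(25\varepsilon)}\right\rceil,\qquad w_0=\varepsilon^J.
$$

We choose $w$ among $w_j=\varepsilon^j$, $1\le j\le J$. Vertices of degree zero contribute nothing and are omitted from the sums over $v$.

**Step 1: reduction to a stopped walk.** Use the parameters in (5). Apply the identity in (4) conditionally on the marks, with the marked vertices as terminals. A marked cluster meets $T$ or contains a green vertex, so

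$$
p\,\mathbb EX^*\le\mathbb E\sum_{C\cap T\ne\emptyset}h(C)^+
+\mathbb E\sum_C\left(1-e^{-\gamma d(C)}\right)|h(C)|.
$$

Bound the first term by (4) with $\lambda=\sqrt\varepsilon\,w$. In the second, use $1-e^{-\gamma d(C)}\le d(C)\min\{\gamma,1/d(C)\}$ and then (7). Since $\sqrt\gamma=5w$,

$$
p\,\mathbb EX^*\le2\sqrt\varepsilon\,wm+\frac{t}{8\sqrt\varepsilon\,w}+5w\sum_vd(v)g_v(w), \tag{11}
$$

where

$$
g_v(w)=\gamma^{-1/2}\,\mathbb E_p\!\left[\min\{\gamma,1/\tau_v\}\,|S_{\tau_v}|\right].
$$

**Step 2: only one range of sizes matters.** The increments of $S_n$ have mean zero and variance at most $1/4$. Apply Doob's inequality to the martingale $S_n$ and to the reversed martingale $S_n/n$. For every real $N>0$, this gives

$$
\mathbb E\max_{n\le N}S_n^2\le N,\qquad \mathbb E\sup_{n>N}(S_n/n)^2\le1/N. \tag{12}
$$

Put $k=1/\gamma$ and $B_v(w)=\{\varepsilon k<\tau_v\le k/\varepsilon\}$. We split the expectation in $g_v(w)$ into three parts.

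- On $\{\tau_v\le\varepsilon k\}$, bound the minimum by $\gamma$. By (12), the contribution is at most $\sqrt\varepsilon$.
- On $\{\tau_v>k/\varepsilon\}$, bound it by $1/\tau_v$. By (12), the contribution is at most $\sqrt\varepsilon$.
- On $B_v(w)$, bound it by $\gamma$. By Cauchy–Schwarz and (12), the contribution is at most $\varepsilon^{-1/2}\mathbb P_p(B_v(w))^{1/2}$.

**Step 3: passage to a common level.** We compare levels through the likelihood ratio of the exploration, in the manner of Newman (1986). The event $B_v(w)$ depends only on $\xi_1,\dots,\xi_n$, where $n=\lfloor k/\varepsilon\rfloor$. Under parameter $1/2$, the likelihood ratio of parameter $p$ for these variables has second moment

$$
(1+w^2)^n\le e^{w^2k/\varepsilon}=e^{1/(25\varepsilon)}.
$$

By Cauchy–Schwarz, $\mathbb P_p(B_v(w))\le e^{1/(50\varepsilon)}\mathbb P_{1/2}(B_v(w))^{1/2}$. Hence

$$
g_v(w)\le2\sqrt\varepsilon+\varepsilon^{-1/2}e^{1/(100\varepsilon)}\,\mathbb P_{1/2}(B_v(w))^{1/4}. \tag{13}
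$$

**Step 4: averaging over windows.** The events

$$
B_v(w_j)=\left\{\varepsilon^{1-2j}/25<\tau_v\le\varepsilon^{-1-2j}/25\right\},\qquad 1\le j\le J,
$$

are disjoint. Their probabilities under $\mathbb P_{1/2}$ sum to at most one. By (13), concavity of the fourth root and the choice of $J$,

$$
\frac1J\sum_{j=1}^Jg_v(w_j)\le2\sqrt\varepsilon+\varepsilon^{-1/2}e^{1/(100\varepsilon)}J^{-1/4}\le3\sqrt\varepsilon.
$$

Multiply by $d(v)$ and sum over $v$. Since $\sum_vd(v)=2m$, some $w=w_j$ satisfies $\sum_vd(v)g_v(w)\le6\sqrt\varepsilon\,m$. For this $w$, Proposition 3, inequality (11) and $p\ge1/4$ give

$$
\mathbb Em_W\le32w\left(32\sqrt\varepsilon\,wm+\frac{t}{8\sqrt\varepsilon\,w}\right)=\tfrac12w^2m+2^{13}t. \qquad ∎
$$

## S5 Proof of Theorem 1

First, take $p=1/2$ and $F=E$. Write $D(\mathcal N)=|\nu_{\mathcal N}'(1/2)|$ and $\Lambda=2^{18}w_0^{-2}$. We claim that, for every integer $i\ge0$ and every network,

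$$
D(\mathcal N)^2\le16\cdot2^{-i}mt+\Lambda^it^2. \tag{14}
$$

The case $i=0$ follows from Proposition 2. Suppose that (14) holds for some $i$ and all networks. Given $\mathcal N$, choose its window by Proposition 4. The reduced network has at most $t$ terminals. By (3), Jensen's inequality, the induction hypothesis and (6),

$$
\begin{aligned}
D(\mathcal N)^2&\le w^{-2}\,\mathbb E\,D(\mathcal N_W)^2\\
&\le w^{-2}\left(16\cdot2^{-i}\,t\,\mathbb Em_W+\Lambda^it^2\right)\\
&\le16\cdot2^{-i-1}mt+w_0^{-2}\left(2^{17}+\Lambda^i\right)t^2.
\end{aligned}
$$

The last term is at most $\Lambda^{i+1}t^2$. This proves (14).

Set

$$
c=\frac{\log2}{2\log(2\Lambda)}\in(0,1/2).
$$

If $m\ge t\ge1$, take $i=\lfloor\log(m/t)/\log(2\Lambda)\rfloor$. Then $\Lambda^it^2\le2^{-i}mt$ and $2^{-i}\le2(m/t)^{-2c}$. Thus (14) gives $D(\mathcal N)^2\le34\,mt\,(m/t)^{-2c}$, and so

$$
D(\mathcal N)\le6\,t^{1/2+c}m^{1/2-c}. \tag{15}
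$$

If $m<t$ or $t=0$, then (15) follows directly from $D(\mathcal N)\le4\sqrt{mt}$.

Second, let $p$ be arbitrary and take $W=(p-\rho,p+\rho]$. Then $\mathbb Em_W\le2\rho m$. By (3), (15) and Jensen's inequality,

$$
2\rho\,|\nu'(p)|\le6\,t^{1/2+c}(2\rho m)^{1/2-c}.
$$

Since $3\sqrt2<5$, this proves the theorem for $F=E$.

Finally, let $F\subseteq E$. Condition on the states of the edges outside $F$, contract the open ones and delete the closed ones. The resulting network has at most $|F|$ edges and at most $t$ terminals. Its influences are the conditional influences of the edges of $F$, and an edge that has become a loop has influence zero. Apply the case just proved and average over the conditioning. ∎

## S6 Proofs for the case studies

### S6.1 Proof of Proposition 5

For $p\in[1/4,3/4]$, Theorem 1 with $t=2$ gives

$$
R'(p)\le5(2/\rho)^{1/2+c}m^{1/2-c}\le40\,m^{1/2-c}.
$$

Integrating over $[1/2-\eta,1/2+\eta]$ yields $1/2\le80\eta\,m^{1/2-c}$, which is the stated bound. ∎

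### S6.2 Proof of Proposition 6

Constants below depend only on $\rho_0$. List the influences in decreasing order as $I_{(1)},I_{(2)},\dots$. Apply Theorem 1 to the $k$ most influential edges to obtain

$$
I_{(k)}\le Ck^{-1/2-c}. \tag{16}
$$

We may assume that $I_{(1)}>0$. Put $k_0=\lceil1/I_{(1)}\rceil$. Since $2c<1$,

$$
\sum_kI_{(k)}^2\le k_0I_{(1)}^2+C^2\sum_{k>k_0}k^{-1-2c}\le C'I_{(1)}^{2c}.
$$

If $I_{(1)}\to0$, noise sensitivity follows from the criterion in Section 4.2.

Conversely, let $f$ be the indicator of connection. Its $p$-biased Fourier coefficient at $\{e\}$ is $\sqrt{p(1-p)}\,I_e$. Hence

$$
\operatorname{Cov}(f(\omega),f(\omega^\delta))=\sum_{A\neq\emptyset}(1-\delta)^{|A|}\hat f(A)^2\ge(1-\delta)p(1-p)I_{(1)}^2,
$$

so noise sensitivity forces $I_{(1)}\to0$.

For the cylinder with $L\ge3$, collapse each end to a terminal. By translation in the periodic coordinates, every value of the influence is shared by at least $L^{d-1}$ edges. Then (16) gives $I_{(1)}\le CL^{-(d-1)/2}\to0$. ∎

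### S6.3 Proof of Proposition 7

Constants below depend only on $\rho_0$, and $\|\cdot\|$ is the supremum norm on $[\rho_0/2,1-\rho_0/2]$. Vertices of degree zero add a constant to $K$, so we remove them.

First, the green set in Example 3 has expected size at most $2\gamma m$. Apply Theorem 1 conditionally on this set and use Jensen's inequality. This gives $\|K_\gamma'\|\le Cm\gamma^{1/2+c}$. For $j\ge0$, put $\gamma=4^{-j}$ and $F_j=K_\gamma-K_{\gamma/4}$. Then

$$
\|F_j'\|\le Cm\,2^{-j(1+2c)}. \tag{17}
$$

Second, we bound the third derivative. We have

$$
F_j(p)=\sum_vd(v)\,\mathbb E_p\,\varphi(d(C_v)),\qquad \varphi(x)=\frac{e^{-\gamma x/4}-e^{-\gamma x}}{x}.
$$

By (7), $0\le\varphi(d(C_v))\le\gamma e^{-\gamma\tau_v/4}$.

An exploration history with $\tau$ steps and $a$ open edges has probability $\pi=p^a(1-p)^{\tau-a}$. The first derivative of $\log\pi$ is $-S_\tau/\{p(1-p)\}$. Its second and third derivatives are bounded in absolute value by $C\tau$. It follows that $|\pi'''|\le C\pi(|S_\tau|^3+\tau^{3/2})$.

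Split according to the integer $i\ge0$ with $i\le\gamma\tau_v<i+1$, and use the maximal moment bound $\mathbb E\max_{n\le N}|S_n|^3\le CN^{3/2}$. We obtain

$$
\|F_j'''\|\le Cm\gamma\sum_{i\ge0}e^{-i/4}\left(\frac{i+1}{\gamma}\right)^{3/2}\le Cm\,2^j. \tag{18}
$$

Third, let $p\in[\rho_0,1-\rho_0]$ and $s=(\rho_0/2)2^{-j(1+c)}$. Taylor's formula, (17) and (18) give

$$
|F_j''(p)|\le\frac{2\|F_j'\|}{s}+\frac{s\|F_j'''\|}{2}\le Cm\,2^{-cj}.
$$

Together with (18), this shows that

$$
|F_j''(p)-F_j''(p')|\le Cm\min\{2^{-cj},\,2^j|p-p'|\}.
$$

The sum of the first bound over $j$ is at most $Cm$. The sum of the second is at most $Cm|p-p'|^{c/(1+c)}$, as one sees by splitting at $2^{j(1+c)}=|p-p'|^{-1}$.

For a fixed graph, $K_\gamma$ is a polynomial in $p$ of degree at most $m$, and its coefficients tend to zero with $\gamma$. The identity

$$
K=(K-K_1)+\sum_{j\ge0}F_j
$$

may therefore be differentiated term by term. The remainder equals $\sum_vd(v)\,\mathbb E[e^{-d(C_v)}/d(C_v)]$. Its first three derivatives are bounded by $Cm$, because $|\pi^{(r)}|\le C\pi\tau^r$ for $1\le r\le3$ and $\tau_v\le d(C_v)$. This proves both inequalities for $K$.

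Finally, let $K^{(L)}$ be the expected number of clusters in the box $V_L=\{1,\dots,L\}^d$, which has at most $d|V_L|$ edges. For a vertex at distance more than $n$ from the boundary, the reciprocals of its cluster sizes in $V_L$ and in $\mathbb Z^d$ differ by at most $1/n$. Hence $K^{(L)}/|V_L|\to\kappa$ pointwise.

These normalized functions are bounded by 1, and by (2) their first derivatives are bounded by $d$. Their second derivatives are uniformly bounded and uniformly Hölder continuous on $[\rho_0,1-\rho_0]$. By the Arzelà–Ascoli theorem, a subsequence converges in $C^2$ on this interval. Its limit is $\kappa$, which inherits the Hölder bound. Since $\rho_0$ is arbitrary, the proof is complete. ∎
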